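\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{art}[theo]{}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Lcal}{\mathscr L}
\newcommand{\hh}{\hat h}
\newcommand{\bb}{\mathbf b}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A height gap for sections of abelian schemes]{A height gap for sections of abelian schemes through a torsion point}
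\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sigma$ be a section with Zariski dense multiples of an abelian scheme of relative dimension $g$ over a curve defined over a number field. For $g\ge2$, the relative Bogomolov conjecture predicts that the N\'eron--Tate height of $\sigma(t)$ is bounded away from zero outside a finite set of parameters $t$. For simple families, this is a conjecture of Zhang. The prediction is known for products of elliptic surfaces. We prove it for arbitrary abelian schemes with $g\ge3$, provided that $\sigma$ meets a torsion multisection transversally at one point, or more generally with contact order at most $g-2$. Nothing is assumed about endomorphisms, variation in moduli or bad reduction. The proof combines equidistribution of small points with an extrapolation along the multiples of $\sigma$.
\end{abstract}

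\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Bogomolov conjecture, proved by Ullmo~\cite{Ull98} and Zhang~\cite{Zha98a}, states that the only subvarieties of an abelian variety over $\Qbar$ with Zariski dense small points are the torsion translates of abelian subvarieties. This paper is about the same question in a family. Let $S$ be a smooth curve over a number field, let $\pi\colon A\to S$ be an abelian scheme of relative dimension $g$, and let $\hh\colon A(\Qbar)\to\R_{\ge0}$ be the fiberwise N\'eron--Tate height of a symmetric relatively ample line bundle. We call a section $\sigma$ of $\pi$ \emph{generating} if its multiples are Zariski dense in $A$. We say that $\sigma$ has a \emph{height gap} if the set
\[
\{t\in S(\Qbar)\mid \hh(\sigma(t))\le\varepsilon\}
\]
is finite for some $\varepsilon>0$.

Zhang~\cite[\S4]{Zha98b} conjectured in 1998 that every non-torsion section has a height gap if $A$ is non-isotrivial, $g\ge2$, and the geometric generic fiber is simple. The \emph{relative Bogomolov conjecture} of Dimitrov, Gao and Habegger~\cite{DGH22} extends this to subvarieties of arbitrary abelian schemes. For curves, it asks for a height gap for every generating section when $g\ge2$.

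The weaker statement that $\sigma(t)$ is torsion for only finitely many $t$ is a theorem of Masser and Zannier~\cite{MZ20}, extended to higher dimension by Gao and Habegger~\cite{GH23}. Their proofs count rational points on transcendental sets and give no information on non-torsion points of small height. A height gap was obtained for products of elliptic surfaces by DeMarco and Mavraki~\cite{DM20}, after work of DeMarco, Wang and Ye~\cite{DWY16} on the Legendre family. K\"uhne~\cite{Kuh24} treated subvarieties of any dimension in fibered products of elliptic curves. These proofs compare the equidistribution measures coming from different factors. If the generic fiber has Picard number one, then there is only one such measure. The difference morphism of Ullmo and Zhang is not available either, since the points $\sigma(t)$ lie in different fibers. We know of no published case of Zhang's conjecture.

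To state our result, suppose that $\sigma$ is not torsion and that $m\sigma(t_0)=0$ for some $t_0\in S(\Qbar)$ and $m\ge1$. The \emph{contact order} of $\sigma$ at $t_0$ is the multiplicity with which $m\sigma$ meets the zero section at $t_0$. It equals $1$ when the intersection is transversal, meaning that the two curves are not tangent.

\begin{theo}\label{theo intro}
Let $\sigma$ be a generating section of an abelian scheme of relative dimension $g\ge3$ over a smooth curve defined over a number field. Assume that $\sigma$ has a torsion value of contact order at most $g-2$. Then $\sigma$ has a height gap.
\end{theo}

Thus a single transversal torsion value rules out an infinite sequence of small values. This is proved as Theorem~\ref{main theorem}. It does not settle the conjectures above in full. A general section has no torsion value, and we prove nothing about such sections, about sections whose contact orders all exceed $g-2$, or about the case $g=2$.

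On the other hand, there is no condition on the abelian scheme besides $g\ge3$, and the hypothesis on $\sigma$ is often easy to verify. In Section~\ref{section applications}, we deduce the following instances of Zhang's conjecture.

\begin{theo}\label{theo applications}
Let $g\ge3$.
\begin{itemize}
\item[(a)] Consider a family of smooth projective curves of genus $g$ over $S$ whose generic Jacobian is geometrically simple. If two sections $P,Q$ cross transversally at some point, then the class $[P-Q]$ has a height gap.
\item[(b)] The difference $[\infty_+-\infty_-]$ of the two points at infinity of the curves $y^2=x^{2g+2}+tx+1$ has a height gap.
\end{itemize}
\end{theo}

The generic Jacobian in (b) has endomorphism ring $\Z$. The torsion values of this section are the parameters for which the associated polynomial Pell equation is solvable, and their finiteness follows from~\cite{MZ20}. Theorem~\ref{theo intro} also gives a proof of the theorem of Masser and Zannier for all generating sections with $g\ge3$ which uses no point counting (Corollary~\ref{cor torsion}).

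The proof of Theorem~\ref{theo intro} rests on a local observation. Suppose that $\sigma(t_0)=0$ with contact order $e$. In a coordinate $z$ at $t_0$, we have $\sigma(z)=\exp(z,z^e\xi(z))$ with $\xi(0)\neq0$. For $w\in\C$, consider the holomorphic disc
\[
\gamma_w(z)=\exp(z,w\xi(z)).
\]
It meets the curve $m\sigma$ wherever $mz^e=w$. A small piece of $\gamma_w$ therefore meets many multiples of $\sigma$, while its area for the Betti form is small. By Jensen's formula, a section $F$ of a line bundle on $A$ which vanishes along $\sigma,2\sigma,\dots,(n-1)\sigma$ is then very small on the part of $n\sigma$ lying over a disc around $t_0$.

If $\sigma$ has no height gap, then a definite proportion of the conjugates of the small points lies in this disc. This follows from the equidistribution theorem of K\"uhne~\cite{Kuh21} and Yuan--Zhang~\cite{YZ26}, which is based on Yuan's estimate for the variation of arithmetic volumes~\cite{Yua08}. The product formula now forces $F$ to vanish along $n\sigma$, and by induction $F=0$.

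To start the induction, we need a non-zero $F$ of very small height. It is built from the coordinates of the points $2^jx$, for $x\in A$, and of the points $q^j\sigma(t)$, for a fixed integer $q$. The latter give functions on $S$ of large degree whose height at small points is bounded. They supply enough unknowns for Siegel's lemma.

The overall scheme is Schneider's method from transcendence theory. Auxiliary functions were applied to small points of a fixed abelian variety by Masser~\cite{Mas84} and by David and Philippon~\cite{DP98}. Bases of sections made from iterates of an endomorphism appear in work of Baker~\cite{Bak06} and Looper~\cite{Loo24}.

\subsection*{Notations and conventions}

Throughout, $k$ is a number field with a fixed embedding $\iota\colon k\to\C$, and complex points are taken with respect to $\iota$. The curve $S$ is smooth and geometrically connected over $k$, with smooth completion $\overline S$. Tensor products of line bundles are written additively.

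For a place $v$ of a number field $k'$, the absolute value $|\cdot|_v$ extends the standard one on $\Q$, and $n_v=[k'_v:\Q_v]/[k':\Q]$. The height of a non-zero vector $c=(c_j)$ over $k'$ is $h(c)=\sum_vn_v\log|c|_v$, where $|c|_v=\max_j|c_j|_v$. We write $d\lambda$ for Lebesgue measure on $\C$. Curvature forms are normalized to represent the first Chern class.

The notation $X\ll Y$ means $X\le cY$ for a constant $c>0$ depending only on $A$, $\sigma$ and the choices fixed in Section~\ref{section preliminaries}. In particular, $c$ never depends on the integers $a$, $n$ and $i$ used below.

\section{Preliminaries}\label{section preliminaries}

We fix a generating section $\sigma$ of $\pi\colon A\to S$, with $g\ge1$. This section contains a local computation at a torsion value and the results from the literature that the proof needs.

\subsection{Projective coordinates}

Any two symmetric relatively ample line bundles on $A$ give N\'eron--Tate heights bounded by constant multiples of each other. The existence of a height gap is therefore independent of the line bundle. It is also unaffected by enlarging $k$, by removing finitely many points from $S$, and by replacing $\sigma$ with a positive multiple, which is again generating.

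\begin{art}\label{coordinates}
We may thus assume that $S$ is affine and that $\hh$ is attached to a symmetric line bundle $\Theta$, trivialized along the zero section, with non-zero global sections $X_0,\dots,X_r$ defining a closed immersion $A\to\Pbb^r_S$. This can be arranged without removing a given point of $S$.

For $x\in A(\Qbar)$, let $h(x)$ be the height of $(X_0(x):\dots:X_r(x))$. A section $\tau$ of $\pi$ induces a morphism $\overline S\to\Pbb^r$, and we denote by $\deg\tau$ the degree of the pull-back of $\mathcal O(1)$. This is the Weil height of $\tau$ over the function field $k(S)$.
\end{art}

\subsection{The Betti form}

\begin{art}\label{betti}
Over $\C$, the line bundle $\Theta$ has a smooth \emph{canonical metric}, whose curvature is the \emph{Betti form} $\beta$ (see \cite{Mok91}, \cite[\S2]{DGH21} and \cite[\S6.2]{YZ26}). We recall its local description.

Over a coordinate disc $U\subset S(\C)$, trivialize the relative Lie algebra and let $\exp\colon U\times\C^g\to A(\C)$ be the exponential map. Choose a holomorphically varying basis $\omega_1(z),\dots,\omega_{2g}(z)$ of the period lattice. The equation $y=\sum_j\bb_j(z,y)\,\omega_j(z)$ defines a real analytic map $\bb\colon U\times\C^g\to\R^{2g}$ which is $\R$-linear in $y$. Then
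\begin{equation}\label{eq betti}
\exp^*\beta=\bb^*\Omega
\end{equation}
for a constant $2$-form $\Omega$ on $\R^{2g}$. The form $\beta$ is semipositive, it is positive on the fibers of $\pi$, and $[m]^*\beta=m^2\beta$.
\end{art}

\begin{art}\label{contact}
Suppose that $\sigma(t_0)=0$ for some $t_0\in S(\C)$, and let $z$ be a coordinate centered at $t_0$. Since $\exp$ is a local isomorphism along the zero section, we can write
\[
\sigma(z)=\exp\bigl(z,z^e\xi(z)\bigr)
\]
near $t_0$, with $\xi$ holomorphic and $\xi(0)\ne0$. The integer $e\ge1$ is the length of the scheme $\sigma^{-1}(0)$ at $t_0$, so it is the contact order. Replacing $\sigma$ by $m\sigma$ replaces $\xi$ by $m\xi$. This shows that the definition in the introduction does not depend on $m$. For $w\in\C$, we define a local holomorphic section of $\pi$ by
\[
\gamma_w(z):=\exp\bigl(z,w\xi(z)\bigr).
\]
\end{art}

\begin{lemma}\label{lemma local}
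In the situation of \ref{contact}, there are $\rho_0>0$ and $c\ge1$ such that the following estimates hold on the closed disc $U=\{|z|\le4\rho_0\}$.
\begin{itemize}
\item[(a)] $c^{-1}|z|^{2e-2}\,d\lambda\le\sigma^*\beta\le c\,|z|^{2e-2}\,d\lambda$.
\item[(b)] $\gamma_w^*\beta\le c\,|w|^2\,d\lambda$ for all $w\in\C$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $p_1(z)=\bb(z,\xi(z))$ and $p_2(z)=\bb(z,\sqrt{-1}\,\xi(z))$. By $\R$-linearity,
\begin{equation}\label{eq linear}
\bb(z,w\xi(z))=\Re(w)\,p_1(z)+\Im(w)\,p_2(z).
\end{equation}
For fixed $w$, the differential of this map is $O(|w|)$, uniformly for $z$ near $0$. Hence (b) follows from \eqref{eq betti}.

Now substitute $w=z^e$ in \eqref{eq linear}. The resulting map has differential
\[
p_1(0)\,d\Re(z^e)+p_2(0)\,d\Im(z^e)+O(|z|^e),
\]
and therefore
\[
\sigma^*\beta=\Bigl(\Omega\bigl(p_1(0),p_2(0)\bigr)\,e^2|z|^{2e-2}+O(|z|^{2e-1})\Bigr)\,d\lambda.
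\]
We have $\Omega(p_1(0),p_2(0))>0$, because $\beta$ is positive on the fiber over $t_0$ and $\xi(0)\ne0$. This proves (a).
\end{proof}

In particular, $\sigma^*\beta$ is not identically zero if $\sigma$ has a torsion value.

\subsection{Small sequences}

In this subsection, we assume that $\sigma^*\beta$ is not identically zero.

\begin{lemma}\label{lemma degree}
There is $\delta>0$ such that $\deg(n\sigma)=\delta n^2+O(1)$ for $n\ge1$.
\end{lemma}

\begin{proof}
The formula holds with $\delta$ equal to the N\'eron--Tate height of $\sigma$ over $k(S)$, so we only have to show that $\delta>0$. The pull-back of the Fubini--Study form to $A(\C)$ is $\beta+dd^c\psi$ for a smooth function $\psi$. Choose a smooth compactly supported function $\chi\colon S(\C)\to[0,1]$ with $\int\chi\,\sigma^*\beta>0$. Then
\[
\deg(n\sigma)\ge\int\chi\,(n\sigma)^*(\beta+dd^c\psi)=n^2\int\chi\,\sigma^*\beta+\int(\psi\circ n\sigma)\,dd^c\chi.
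\]
The last integral is bounded independently of $n$, since $\pi$ is proper.
\end{proof}

\begin{defi}
A \emph{small sequence} is a sequence $(t_i)$ of distinct points of $S(\Qbar)$ with $\hh(\sigma(t_i))\to0$.
\end{defi}

The section $\sigma$ has a height gap if and only if there is no small sequence. The next lemma is a consequence of Silverman's results on specialization~\cite{Sil83}.

\begin{lemma}\label{lemma bounded}
There is $c_0>0$ with the following property. If $(t_i)$ is a small sequence and $n\ge1$, then $h(n\sigma(t_i))\le c_0$ for all sufficiently large $i$.
\end{lemma}

The threshold for $i$ depends on $n$, but the constant $c_0$ does not.

\begin{proof}
Let $h_S\ge0$ be a Weil height on $\overline S$ for a $\Q$-divisor of degree one. The Silverman--Tate theorem (\cite[Theorem A]{Sil83}, see also \cite[Appendix A]{DGH21}) gives $c>0$ with
\begin{equation}\label{eq ST}
|h(x)-\hh(x)|\le c\,\bigl(1+h_S(\pi(x))\bigr)\qquad(x\in A(\Qbar)).
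\end{equation}
By Lemma~\ref{lemma degree}, we can fix $m$ with $\deg(m\sigma)>c+1$. A divisor of positive degree on $\overline S$ is ample, so $h(m\sigma(t))\ge(c+1)h_S(t)-O(1)$. Together with \eqref{eq ST}, this gives $h_S(t)\le m^2\hh(\sigma(t))+O(1)$. Hence $h_S(t_i)\ll1$ for large $i$. Now apply \eqref{eq ST} to $n\sigma(t_i)$, whose N\'eron--Tate height tends to zero.
\end{proof}

Our assumption on $\sigma^*\beta$ says that the curve $\sigma(S)$ is non-degenerate. The following statement is the case of curves of \cite[Theorem 1]{Kuh21} and of \cite[Theorem 6.2.3]{YZ26}.

\begin{theo}[K\"uhne, Yuan--Zhang]\label{equidistribution}
The measure $\sigma^*\beta$ on $S(\C)$ has finite mass. Let $\mu$ be the probability measure proportional to it. For a small sequence $(t_i)$, let $\mu_i$ be the average of the Dirac masses at the points $\tau(t_i)$, where $\tau\colon k(t_i)\to\C$ runs over the embeddings extending $\iota$. Then $\int f\,d\mu_i\to\int f\,d\mu$ for every continuous function $f$ of compact support on $S(\C)$.
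\end{theo}

We will use this in the form $\liminf_i\mu_i(D)\ge\mu(D)$ for open sets $D\subset S(\C)$.

\subsection{Siegel's lemma}

\begin{lemma}\label{siegel}
Let $W\subset k^N$ be a subspace of dimension at least $N/2$. Suppose that $W\otimes_k\Qbar$ is the common kernel of a family of non-zero linear forms over $\Qbar$ of height at most $H$, where $H\ge0$. Then $W$ contains a non-zero vector $c$ with
\[
h(c)\le H+\tfrac12\log N+c_k,
\]
where $c_k$ depends only on $k$.
\end{lemma}

\begin{proof}
Let $h_2(W)$ be the height of the Pl\"ucker vector of $W$, formed with Euclidean norms at the Archimedean places. It is invariant under field extension and equals the height of the annihilator of $W$. Choose a basis of this annihilator among the given forms. Hadamard's inequality gives
\[
h_2(W)\le(N-\dim W)\bigl(H+\tfrac12\log N\bigr).
\]
By the theorem of Bombieri and Vaaler (\cite{BV83}, \cite[Theorem 2.9.4]{BG06}), the space $W$ has a basis whose heights have sum at most $h_2(W)+c_k\dim W$. Take a basis vector of least height.
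\end{proof}

\section{An auxiliary section of small height}\label{section auxiliary}

In this section and the next, we assume that $\sigma(t_0)=0$ for a point $t_0\in S(k)$, with contact order $e$. We keep the disc $U$ and the radius $\rho_0$ of Lemma~\ref{lemma local}. Assuming that a small sequence exists, we construct a section of a line bundle on $A$ which vanishes along many multiples of $\sigma$ and whose height is logarithmic in its degree.

\subsection{Monomials}

\begin{defi}
A \emph{list} of length $\ell\ge1$ is a tuple $\varphi=(\varphi_1,\dots,\varphi_\ell)$ of $S$-morphisms $A\to A$, each of the form $[m]$ or $(m\sigma)\circ\pi$ for some $m\ge1$. Its \emph{bidegree} is $(L,M)$, where $L$ is the sum of the numbers $m^2$ over the entries of the first kind and $M$ is the corresponding sum for the second kind. We put
\[
\Lcal:=\varphi_1^*\Theta+\dots+\varphi_\ell^*\Theta.
\]
A \emph{monomial} is a section of $\Lcal$ of the form $\varphi_1^*X_{j_1}\cdots\varphi_\ell^*X_{j_\ell}$.
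\end{defi}

\begin{art}\label{norms}
The monomials generate $\Lcal$. Let $F\in H^0(A,\Lcal)$, let $x\in A(k')$ for a finite extension $k'$ of $k$, and let $v$ be a place of $k'$. Using any trivialization of $\Lcal$ at $x$, we set
\[
\|F(x)\|_v:=\frac{|F(x)|_v}{\max_P|P(x)|_v},
\]
where $P$ runs over all monomials. The same formula defines a metric $\|\cdot\|_\iota$ on $\Lcal$ over $A(\C)$.

The vector $(P(x))_P$ is the Segre product of the coordinate vectors of the points $\varphi_\nu(x)$. Its height is therefore
\[
h_\varphi(x):=\sum_{\nu=1}^\ell h(\varphi_\nu(x)).
\]
If $F(x)\ne0$, then the product formula gives
\begin{equation}\label{eq product}
\sum_vn_v\log\|F(x)\|_v=-h_\varphi(x).
\end{equation}

The canonical metric of $\Theta$ induces a second metric $\|\cdot\|_{\mathrm{can}}$ on $\Lcal$. By \ref{betti}, its curvature is
\begin{equation}\label{eq curvature}
L\beta+M\pi^*\sigma^*\beta.
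\end{equation}
\end{art}

In the next lemma, the bidegree controls dimensions, whereas the length controls heights and norms.

\begin{lemma}\label{lemma list}
The following estimates hold with constants independent of the list and of $n\ge1$.
\begin{itemize}
\item[(a)] The pull-backs of the monomials by $n\sigma$ span a $k$-vector space of dimension $\ll Ln^2+M$.
\item[(b)] If $(t_i)$ is a small sequence, then $h_\varphi(n\sigma(t_i))\le c_0\ell$ for all sufficiently large $i$.
\item[(c)] On $\pi^{-1}(U)$, we have $\bigl|\log(\|\cdot\|_\iota/\|\cdot\|_{\mathrm{can}})\bigr|\le c_1\ell$ for a constant $c_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Each section $\varphi_\nu\circ n\sigma$ is a multiple of $\sigma$, namely $mn\sigma$ or $m\sigma$. Thus (b) follows from Lemma~\ref{lemma bounded}. The pull-backs in (a) extend to sections of a line bundle on $\overline S$ of degree $\sum_\nu\deg(\varphi_\nu\circ n\sigma)$, which is $\ll Ln^2+M$ by Lemma~\ref{lemma degree}. The space of sections has dimension at most this degree plus one, and (a) follows. Finally, the two metrics on $\Theta$ are comparable on the compact set $\pi^{-1}(U)$, and every $\varphi_\nu$ preserves this set. This gives (c).
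\end{proof}

\subsection{Linear independence}

We need short lists with many independent monomials. We treat the fiber and the base separately.

\begin{lemma}\label{lemma fiber}
There is $d\ge1$ with the following property. For $a\ge1$, consider the list in which each of $[1],[2],\dots,[2^{a-1}]$ occurs $d$ times. It has $4^{ga}$ monomials which are linearly independent over $k(S)$.
\end{lemma}

\begin{proof}
The function field $E$ of $A$ has degree $4^g$ over $[2]^*E$, and it is generated over $k(S)$ by the ratios $X_j/X_0$. Hence it has a basis over $[2]^*E$ consisting of power products of these ratios. For $d$ large enough, we can write the basis as $(Y_l/X_0^d)_{1\le l\le4^g}$, with $Y_l$ a power product of degree $d$ in $X_0,\dots,X_r$.

Its pull-back by $[2^j]$ is a basis of $[2^j]^*E$ over $[2^{j+1}]^*E$. Consequently, the products $\prod_{j=0}^{a-1}[2^j]^*(Y_{l_j}/X_0^d)$ form a basis of $E$ over $[2^a]^*E$. This last field contains $k(S)$, so the monomials $\prod_j[2^j]^*Y_{l_j}$ are as required.
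\end{proof}

\begin{lemma}\label{lemma base}
Let $q$ be a sufficiently large integer and put $B=\lfloor q^2/(8r)\rfloor$. For $b\ge1$, consider the list in which each of $(q\sigma)\circ\pi,\dots,(q^b\sigma)\circ\pi$ occurs $B-1$ times. It has $B^b$ monomials which are linearly independent over $k$. They are pulled back from $S$.
\end{lemma}

\begin{proof}
We take $q$ so large that $B\ge2$ and $\delta n^2/2\le\deg(n\sigma)\le2\delta n^2$ for $n\ge q$. For each $j\ge1$, choose a coordinate $Z_j\in\{X_0,\dots,X_r\}$ which does not vanish identically on $q^j\sigma$. The quotients of the other $r$ coordinates by $Z_j$ pull back to rational functions on $\overline S$. Their degrees are at most $\deg(q^j\sigma)$, and the sum of their degrees is at least $\deg(q^j\sigma)$. Hence there is a coordinate $Z_j'$ such that $f_j:=(q^j\sigma)^*(Z_j'/Z_j)$ satisfies
\begin{equation}\label{eq degree f}
\frac{\delta}{2r}\,q^{2j}\le\deg f_j\le2\delta q^{2j}.
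\end{equation}

We claim that the functions $f_1^{l_1}\cdots f_b^{l_b}$ with $0\le l_j<B$ are linearly independent over $k$. We use induction on $b$, the case $b=0$ being trivial. By the induction hypothesis, a non-trivial relation exhibits $f_b$ as a root of a non-zero polynomial whose coefficients are $k$-linear combinations of the functions $f_1^{l_1}\cdots f_{b-1}^{l_{b-1}}$. The poles of these coefficients are bounded by $B-1$ times the sum of the polar divisors of $f_1,\dots,f_{b-1}$. By Gauss's lemma, the height of a root of a polynomial over $k(S)$ is at most the projective height of the polynomial. Therefore
\[
\deg f_b\le(B-1)\sum_{j<b}\deg f_j\le4\delta(B-1)q^{2b-2}<\frac{\delta}{2r}\,q^{2b}.
\]
This contradicts \eqref{eq degree f} and proves the claim. Multiplying by $\prod_j(q^j\sigma)^*Z_j^{B-1}$ and pulling back by $\pi$, we obtain the desired monomials.
\end{proof}

\subsection{Vanishing along the first multiples}

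The hypothesis on the contact order is used only in the next statement.

\begin{prop}\label{prop auxiliary}
Assume that $e\le g-2$ and that there is a small sequence. Let $a$ be a sufficiently large integer, and put
\[
T:=4^a,\qquad K:=T^{e+1/2}=2^{(2e+1)a}.
\]
Then there is a list of length $\ell$ and bidegree $(L,M)$ with
\begin{equation}\label{eq parameters}
\ell\ll a,\qquad L\ll T,\qquad M\ll K^2T^{-1/8},
\end{equation}
and there is a non-zero section $F=\sum_{j=1}^Nc_jP_j$ of $\Lcal$, with monomials $P_j$ and $c\in k^N$, such that
\begin{itemize}
\item[(a)] $\log N\ll a$ and $h(c)\ll a$;
\item[(b)] $(n\sigma)^*F=0$ for $1\le n\le K$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\kappa=1/(16e+8)$, so that $K^{2\kappa}=T^{1/8}$. We fix $q$, independently of $a$, so large that Lemma~\ref{lemma base} applies and $B\ge q^{2(1-\kappa)}$. Let $b$ be the largest integer with $q^{2b}\le K^2T^{-1/8}$. For large $a$, we have $1\le b\ll a$.

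We concatenate the lists of Lemmas~\ref{lemma fiber} and~\ref{lemma base}. Then
\[
\ell=da+(B-1)b,\qquad L=d\sum_{j=0}^{a-1}4^j,\qquad M=(B-1)\sum_{j=1}^bq^{2j},
\]
which gives \eqref{eq parameters}. The products of the monomials provided by the two lemmas are $N:=T^gB^b$ monomials $P_1,\dots,P_N$. They are linearly independent over $k$, since the first factors are independent over $k(S)$ and the second factors come from $S$ and are independent over $k$. Clearly $\log N\ll a$. By the choice of $q$ and $b$,
\[
B^b\ge q^{2b(1-\kappa)}\ge q^{2b}K^{-2\kappa}\gg K^2T^{-1/4}.
\]
As $g\ge e+2$, we obtain
\begin{equation}\label{eq unknowns}
N\gg T^{e+7/4}K^2=T^{5/4}K^3.
\end{equation}

Let $W\subset k^N$ be the space of vectors $c$ for which $\sum_jc_jP_j$ satisfies (b). By Lemma~\ref{lemma list}(a), its codimension is
\[
\ll K(LK^2+M)\ll TK^3.
\]
Comparing with \eqref{eq unknowns}, we see that $\dim W\ge N/2$ for large $a$.

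Let $(t_i)$ be a small sequence. Choose $i_0$ such that the bound of Lemma~\ref{lemma list}(b) holds for all $n\le K$ and $i\ge i_0$. The points $t_i$ with $i\ge i_0$ are Zariski dense in $S_{\Qbar}$. Hence $W\otimes_k\Qbar$ is defined by the equations
\[
\sum_{j=1}^Nc_jP_j(n\sigma(t_i))=0\qquad(1\le n\le K,\ i\ge i_0).
\]
The coefficients of such an equation are among the values of all monomials at $n\sigma(t_i)$. So each non-trivial equation has height at most $h_\varphi(n\sigma(t_i))\le c_0\ell$. Lemma~\ref{siegel} gives a non-zero $c\in W$ with $h(c)\ll a$. The corresponding section $F$ is non-zero because the $P_j$ are independent.
\end{proof}

\section{The height gap}\label{section gap}

We now show that the section $F$ of Proposition~\ref{prop auxiliary} would have to vanish along all multiples of $\sigma$.

\subsection{A Schwarz lemma at a torsion value}

This subsection is purely complex analytic.

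\begin{prop}\label{schwarz}
There is $c_2>0$ with the following property. Consider a list of bidegree $(L,M)$ and a section $F$ of $\Lcal$. Let $n\ge2$, and assume that $(m\sigma)^*F=0$ for all integers $m$ with $n/2\le m<n$. Then for $|z_0|\le\rho\le\rho_0$, we have
\[
\log\|F(n\sigma(z_0))\|_{\mathrm{can}}\le\log\sup_{\pi^{-1}(U)}\|F\|_{\mathrm{can}}-\lfloor n/2\rfloor+c_2\bigl(Ln^2\rho^{2e+2}+M\rho^{2e}\bigr).
\]
\end{prop}

\begin{proof}
We may assume that $F(n\sigma(z_0))\ne0$. Then $z_0\ne0$, since all multiples of $\sigma$ agree at $t_0$. Put $w=nz_0^e$ and $f=\gamma_w^*F$. We have $\gamma_w(z_0)=n\sigma(z_0)$. Let $\Delta$ be the closed disc with center $z_0$ and radius $R=3|z_0|$. It is contained in $\{|z|\le4|z_0|\}\subset U$.

For each of the $\lfloor n/2\rfloor$ integers $m$ with $n/2\le m<n$, put $z_m=(n/m)^{1/e}z_0$, using the positive real root. Then $mz_m^e=w$, so
\[
\gamma_w(z_m)=\exp\bigl(z_m,mz_m^e\xi(z_m)\bigr)=m\sigma(z_m).
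\]
Thus the points $z_m$ are distinct zeros of $f$, and they satisfy $0<|z_m-z_0|\le|z_0|=R/3$.

By \eqref{eq curvature}, the curvature of $\gamma_w^*\Lcal$ is $\theta=L\gamma_w^*\beta+M\sigma^*\beta$. Lemma~\ref{lemma local} gives
\[
\theta\ll\bigl(Ln^2|z_0|^{2e}+M|z_0|^{2e-2}\bigr)\,d\lambda\qquad\text{on }\Delta.
\]
Jensen's formula yields
\[
\log\|f(z_0)\|_{\mathrm{can}}\le\log\sup_\Delta\|f\|_{\mathrm{can}}-\sum_m\log\frac R{|z_m-z_0|}+\int_\Delta\log\frac R{|z-z_0|}\,\theta.
\]
Each term of the sum is at least $\log3>1$. Since $\int_\Delta\log(R/|z-z_0|)\,d\lambda$ is a constant multiple of $R^2$, the last integral is $\ll Ln^2|z_0|^{2e+2}+M|z_0|^{2e}$. The claim follows.
\end{proof}

\subsection{Main result}

\begin{theo}\label{main theorem}
Let $\sigma$ be a generating section of an abelian scheme $A\to S$ of relative dimension $g$. If $\sigma$ has a torsion value of contact order $e\le g-2$, then $\sigma$ has a height gap.
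\end{theo}

\begin{proof}
After enlarging $k$ and replacing $\sigma$ by a multiple, we are in the situation of \ref{coordinates} and Section~\ref{section auxiliary}. Suppose that there is a small sequence $(t_i)$. Let $a$ be a large integer and take $T$, $K$ and $F=\sum_jc_jP_j$ from Proposition~\ref{prop auxiliary}. Since $F\ne0$ and $\sigma$ is generating, there is a least $n\ge1$ with $(n\sigma)^*F\ne0$. We have $n>K$.

We first bound $F$ along $n\sigma$ near $t_0$. Define $\rho>0$ by
\[
\rho^{2e}=a^2/n,
\]
and let $D=\{|z|<\rho\}$. As $n>K$, we have $\rho\le\rho_0$ for large $a$. By \eqref{eq parameters},
\begin{align*}
Ln^2\rho^{2e+2}&=n\,La^2(a^2/n)^{1/e}\ll n\,a^4TK^{-1/e}=n\,a^4T^{-1/(2e)},\\
M\rho^{2e}&=n\,Ma^2/n^2\ll n\,a^2T^{-1/8}.
\end{align*}
Since $T=4^a$, both factors of $n$ on the right tend to zero with $a$. Hence for all $a$ beyond a bound independent of $n$, we have
\[
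-\lfloor n/2\rfloor+c_2\bigl(Ln^2\rho^{2e+2}+M\rho^{2e}\bigr)\le-n/3.
\]
The triangle inequality gives $\|F\|_\iota\le N|c|_\iota$ on $A(\C)$. By minimality of $n$, Proposition~\ref{schwarz} applies. Using Lemma~\ref{lemma list}(c) twice, we obtain
\begin{equation}\label{eq small}
\log\|F(n\sigma(z))\|_\iota\le\log|c|_\iota+\log N+2c_1\ell-n/3\qquad(z\in D).
\end{equation}

Next we apply the product formula, keeping $a$ and $n$ fixed. Put $k_i=k(t_i)$ and $x_i=n\sigma(t_i)\in A(k_i)$. The section $(n\sigma)^*F$ has finitely many zeros, so $F(x_i)\ne0$ for large $i$. By \eqref{eq product} and Lemma~\ref{lemma list}(b),
\begin{equation}\label{eq lower}
\sum_vn_v\log\|F(x_i)\|_v\ge-c_0\ell
\end{equation}
for large $i$, where $v$ runs over the places of $k_i$.

At a finite place, we have $\|F(x_i)\|_v\le|c|_v$. We write the Archimedean part of the sum as a sum over the embeddings $\tau\colon k_i\to\C$, each of weight $1/[k_i:\Q]$. For every $\tau$, we have $\|F(x_i)\|_\tau\le N|c|_\tau$. Exactly $[k_i:k]\,\mu_i(D)$ embeddings extend $\iota$ and send $t_i$ into $D$, and for these we use \eqref{eq small} instead. Summing over all places gives
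\begin{equation}\label{eq upper}
\sum_vn_v\log\|F(x_i)\|_v\le h(c)+\log N+2c_1\ell-\frac{n\,\mu_i(D)}{3[k:\Q]}.
\end{equation}

The quantities $\ell$, $\log N$ and $h(c)$ are $\ll a$. Thus \eqref{eq lower} and \eqref{eq upper} imply $n\,\mu_i(D)\ll a$ for all large $i$. Letting $i\to\infty$ and using Theorem~\ref{equidistribution}, we get
\[
n\,\mu(D)\ll a.
\]
On the other hand, Lemma~\ref{lemma local}(a) gives $\mu(D)\gg\rho^{2e}=a^2/n$. Therefore $a^2\ll a$, with a constant independent of $a$ and $n$. This is impossible for large $a$, so there is no small sequence.
\end{proof}

\begin{rem}
The bound $e\le g-2$ is the limit of this choice of parameters. Up to small powers, Siegel's lemma requires $TK^3\ll T^gM$, while the extrapolation requires $M\ll K^2$ and $K\gg T^e$. So $K$ must lie strictly between $T^e$ and $T^{g-1}$. For $g=2$, there is no such $K$ even when $e=1$.
\end{rem}

\section{Applications}\label{section applications}

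We prove Theorem~\ref{theo applications} and then turn to the finiteness of torsion values.

\subsection{Jacobians and Pell's equation}

If the geometric generic fiber of $A$ is simple, then every non-torsion section is generating. Moreover, a non-zero section which vanishes at some point is not torsion, because the group schemes $A[m]$ are \'etale over $S$. For such $A$ with $g\ge3$, Theorem~\ref{main theorem} therefore applies to every section crossing the zero section transversally.

\begin{cor}\label{cor jacobian}
Let $\mathscr C\to S$ be a family of smooth projective curves of genus $g\ge3$ whose generic Jacobian is geometrically simple. Let $P,Q$ be distinct sections which meet at some point with intersection multiplicity at most $g-2$. Then the section $[P-Q]$ of the relative Jacobian has a height gap.
\end{cor}

\begin{proof}
The Abel--Jacobi map based at $Q$ is a closed immersion of $\mathscr C$ into its relative Jacobian, and it identifies $Q$ with the zero section. Hence the scheme where $[P-Q]$ vanishes is the scheme where $P$ and $Q$ agree. The contact order is thus the intersection multiplicity, and Theorem~\ref{main theorem} applies.
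\end{proof}

\begin{cor}\label{cor pell}
Let $g\ge3$ and let $S\subset\mathbb A^1_\Q$ be the open set of parameters $t$ for which $x^{2g+2}+tx+1$ is separable. For the family of smooth projective curves $y^2=x^{2g+2}+tx+1$ over $S$, the class $[\infty_+-\infty_-]$ has a height gap.
\end{cor}

\begin{proof}
We first check simplicity. Put $n=2g+2$. The roots of $x^n+tx+1$ form the fiber over $t$ of the map $x\mapsto-(x^n+1)/x$. Away from its poles, the critical points of this map are the solutions of $(n-1)x^n=1$. They are simple, and the critical values $-n/((n-1)x)$ are distinct. So the monodromy group is transitive and generated by transpositions. Hence the polynomial has Galois group $\mathfrak S_n$ over $\Qbar(t)$. Zarhin's theorem~\cite{Zar00} states that, in characteristic zero, the Jacobian of $y^2=f(x)$ has geometric endomorphism ring $\Z$ if $f$ has degree $n\ge5$ and Galois group $\mathfrak S_n$. The generic Jacobian is therefore geometrically simple.

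In the coordinates $x'=1/x$ and $y'=y/x^{g+1}$, the equation of the curve becomes
\[
(y'+1)(y'-1)=(x')^{2g+1}(t+x'),
\]
and $\infty_\pm=(0,\pm1)$. There is a further section $P=(-t,-1)$. On the generic fiber, the function $(y'+1)/(x')^{g+1}$ has divisor $P+g\,\infty_--(g+1)\,\infty_+$. It follows that
\[
(g+1)\,[\infty_+-\infty_-]=[P-\infty_-].
\]
We have $0\in S$, and $x'$ is a coordinate on the fibers near $\infty_-$. Thus $P$ and $\infty_-$ cross transversally at $t=0$, and we conclude by Corollary~\ref{cor jacobian}.
\end{proof}

\subsection{Torsion values}

The following statement is due to Masser and Zannier~\cite{MZ20}. It follows from Theorem~\ref{main theorem} because an infinite set of torsion values must contain a transversal one.

\begin{cor}\label{cor torsion}
A generating section $\sigma$ of an abelian scheme $A\to S$ of relative dimension $g\ge3$ has only finitely many torsion values.
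\end{cor}

\begin{proof}
Otherwise there is a small sequence $(t_i)$ with all $\sigma(t_i)$ torsion. By Lemma~\ref{lemma local}(a), applied to a multiple of $\sigma$, there is a non-empty open set $D\subset S(\C)$ on which $\sigma^*\beta$ is strictly positive. By Theorem~\ref{equidistribution}, some conjugate $t$ of some $t_i$ lies in $D$. The point $\sigma(t)$ is torsion. If its contact order were at least $2$, then $\sigma^*\beta$ would vanish at $t$ by Lemma~\ref{lemma local}(a). So the contact order is $1\le g-2$. Theorem~\ref{main theorem} now gives a height gap, which contradicts the existence of $(t_i)$.
\end{proof}

\begin{thebibliography}{DWY16}

\bibitem[Bak06]{Bak06} M.~Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem[BG06]{BG06} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, New Math. Monogr., vol.~4, Cambridge Univ. Press, 2006.

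\bibitem[BV83]{BV83} E.~Bombieri and J.~Vaaler, \emph{On Siegel's lemma}, Invent. Math. \textbf{73} (1983), 11--32.

\bibitem[DP98]{DP98} S.~David and P.~Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es de vari\'et\'es ab\'eliennes}, Contemp. Math. \textbf{210} (1998), 333--364.

\bibitem[DM20]{DM20} L.~DeMarco and N.\,M.~Mavraki, \emph{Variation of canonical height and equidistribution}, Amer. J. Math. \textbf{142} (2020), 443--473.

\bibitem[DWY16]{DWY16} L.~DeMarco, X.~Wang and H.~Ye, \emph{Torsion points and the Latt\`es family}, Amer. J. Math. \textbf{138} (2016), 697--732.

\bibitem[DGH21]{DGH21} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. (2) \textbf{194} (2021), 237--298.

\bibitem[DGH22]{DGH22} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{A consequence of the relative Bogomolov conjecture}, J. Number Theory \textbf{230} (2022), 146--160.

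\bibitem[GH23]{GH23} Z.~Gao and P.~Habegger, \emph{The relative Manin--Mumford conjecture}, arXiv:2303.05045.

\bibitem[K\"uh21a]{Kuh21} L.~K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem[K\"uh21b]{Kuh24} L.~K\"uhne, \emph{The relative Bogomolov conjecture for fibered products of elliptic curves}, arXiv:2103.06203.

\bibitem[Loo24]{Loo24} N.~Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, preprint, 2024.

\bibitem[Mas84]{Mas84} D.~Masser, \emph{Small values of the quadratic part of the N\'eron--Tate height on an abelian variety}, Compositio Math. \textbf{53} (1984), 153--170.

\bibitem[MZ20]{MZ20} D.~Masser and U.~Zannier, \emph{Torsion points, Pell's equation, and integration in elementary terms}, Acta Math. \textbf{225} (2020), 227--312.

\bibitem[Mok91]{Mok91} N.~Mok, \emph{Aspects of K\"ahler geometry on arithmetic varieties}, Proc. Sympos. Pure Math. \textbf{52}, Part 2 (1991), 335--396.

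\bibitem[Sil83]{Sil83} J.\,H.~Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. \textbf{342} (1983), 197--211.

\bibitem[Ull98]{Ull98} E.~Ullmo, \emph{Positivit\'e et discr\'etion des points alg\'ebriques des courbes}, Ann. of Math. (2) \textbf{147} (1998), 167--179.

\bibitem[Yua08]{Yua08} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008), 603--649.

\bibitem[YZ26]{YZ26} X.~Yuan and S.-W.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, Ann. of Math. Stud., Princeton Univ. Press, 2026; arXiv:2105.13587.

\bibitem[Zar00]{Zar00} Yu.\,G.~Zarhin, \emph{Hyperelliptic Jacobians without complex multiplication}, Math. Res. Lett. \textbf{7} (2000), 123--132.

\bibitem[Zha98a]{Zha98a} S.-W.~Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. (2) \textbf{147} (1998), 159--165.

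\bibitem[Zha98b]{Zha98b} S.-W.~Zhang, \emph{Small points and Arakelov theory}, Proceedings of the International Congress of Mathematicians (Berlin, 1998), Doc. Math., Extra Vol.~II (1998), 217--225.

\end{thebibliography}

\end{document}
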